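\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Hom{{\rm Hom}}
\def\Aut{{\rm Aut}}
\def\Out{{\rm Out}}
\def\Ind{{\rm Ind}}
\def\Inf{{\rm Inf}}
\def\Id{{\rm id}}
\def\GL{{\rm GL}}
\def\Sp{{\rm Sp}}
\def\St{{\rm St}}
\def\Ch{{\rm Ch}}
\def\CC{\mathsf{C}}
\def\Y{\mathcal{Y}}
\def\LY{\mathcal{L}_{\mathcal Y}}
\def\RY{\mathcal{R}_{\mathcal Y}}
\def\OY{\mathcal{O}_{\mathcal Y}}

\newcounter{prop}[section]
\renewcommand{\theprop}{\thesection.\arabic{prop}}
\newcommand{\result}[1]{\par\medskip\refstepcounter{prop}\noindent{\bf\theprop.\ #1.}\ \begingroup\it}
\newcommand{\fresult}{\endgroup\par\smallskip}
\def\pf{\par\medskip\noindent{\bf Proof. }}
\def\endpf{\hfill$\square$\par\bigskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\large\bf Higher Brauer relations, the Dade group,}
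\centerline{\large\bf and the Whitehead conjecture for $K$-theory}
\vspace{1cm}\par
\begin{footnotesize}
\noindent{\bf Abstract :}
Let $p$ be a prime. We construct an explicit resolution of the character ring, viewed as a functor on finite $p$-groups. Its $k$-th term is built from an extraspecial group of order $p^{2k+1}$ and the Steinberg module of $\Sp_{2k}(p)$. For odd~$p$, this extends the sectional characterization of the Dade group to every cohomological degree, and it answers a question of Bouc and Th\'evenaz on the relations between Brauer relations. For every~$p$, it implies that the rank filtration of connective complex $K$-theory gives an exact sequence of $p$-adic homotopy groups, as conjectured by Arone and Lesh.
\end{footnotesize}

\section{Introduction}

\noindent
Let $G$ be a finite $p$-group. When $p$ is odd, Bouc and Th\'evenaz~\cite{BT} recovered the Dade group $D(G)$ as an inverse limit over the subquotients of~$G$ of order at most~$p^3$ and exponent dividing~$p$. The only non-abelian group in this list is the extraspecial group of order~$p^3$. It appears because of a theorem of Bouc~\cite{Bo}, which was a decisive step in the classification of endo-permutation modules. The theorem says that this group carries a generator of the functor~$K$ of {\em Brauer relations}, the kernel of the surjection from the Burnside functor~$B$ to the functor~$R_\Q$ of rational representations. Remark~5.2 of~\cite{BT} leaves open whether the relations between Brauer relations also come from this group and from elementary abelian groups. In this paper we determine these relations, the relations between them, and so on in all degrees.

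Two classical results suggest the shape of the answer. The first concerns complex characters. Every character of~$G$ is a sum of monomial characters, and Langlands and Deligne~\cite{De} showed that the relations between monomial characters come from abelian groups and from groups of Heisenberg type. The second is the Whitehead conjecture, proved by Kuhn and Priddy~\cite{Ku,KP}. It resolves the Eilenberg--MacLane spectrum~$H\Z$ by summands of the classifying spaces of elementary abelian groups, cut out by the Steinberg modules of the groups~$\GL_k(p)$. We show that the first result is the beginning of a resolution of the second kind, with extraspecial groups and symplectic groups.

Let $\mu$ be a group of complex roots of unity of $p$-power order, finite or not, with $|\mu|>2$. Let $R_\mu(G)$ be the group of virtual characters of~$G$ with values in~$\Q(\mu)$. Put $\Gamma_0=\mu$. For $k\geq1$, let $\Gamma_k$ be the central product of~$\mu$ with an extraspecial group of order~$p^{2k+1}$, of exponent~$p$ if $p$ is odd. The group $\Sp_{2k}(p)$ acts on~$\Gamma_k$ by outer automorphisms, and we write $\St_k$ for its integral Steinberg module. Let $A(G,\Gamma)$ be the free abelian group on the conjugacy classes of pairs consisting of a subgroup $T\leq G$ and a homomorphism $T\to\Gamma$. Taking coinvariants, set
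$$P_k(G)=\big(\Z_p\otimes A(G,\Gamma_k)\otimes\St_k\big)_{\Sp_{2k}(p)}\;.$$
Here is the main theorem.

\result{Theorem}\label{main}
For every prime $p$ and every finite $p$-group~$G$, there is an exact sequence
$$\cdots\longrightarrow P_2(G)\longrightarrow P_1(G)\longrightarrow P_0(G)\longrightarrow\Z_p\otimes R_\mu(G)\longrightarrow0\;,$$
compatible with restriction, induction, inflation and isomorphisms. If $\mu$ is finite, it is a projective resolution in the category of $\Z_p$-linear functors with these operations.
\fresult

The differentials are given by a closed formula in Section~\ref{secmain}. Our first application concerns limits over sections. Let $\Y$ be a non-empty class of $p$-groups closed under taking sections. As in~\cite{BT}, we write $\OY$ for the restriction of biset functors to~$\Y$, and $\LY$ and $\RY$ for its left and right adjoints, which are the direct and inverse limits over the sections lying in~$\Y$. For odd~$p$, let $X_n$ be the extraspecial group of order~$p^{2n+1}$ and exponent~$p$, with $X_0=C_p$.

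\result{Theorem}\label{dade}
Let $p$ be odd and let $n\geq2$. The following are equivalent.
\begin{itemize}
\item[(a)] $X_n\in\Y$.
\item[(b)] The unit $D\to\RY\OY D$ is an isomorphism, and the derived functors $R^i\RY$ vanish on $\OY D$ for $0<i<n$.
\item[(c)] The counit $\LY\OY K\to K$ is an isomorphism, and the derived functors $L_i\LY$ vanish on $\OY K$ for $0<i<n-1$.
\end{itemize}
\fresult

The theorem of~\cite{BT} is the analogue of (a)$\Rightarrow$(b) for $n=1$, where $C_p^3$ must be added to~$\Y$, and our proof gives it again. Taking $n=2$, we see that $K$ is the direct limit over~$\Y$ exactly when $\Y$ contains the extraspecial group of order~$p^5$ and exponent~$p$. So the functor~$M$ of \cite[Remark~5.2]{BT} is not zero. It involves the Steinberg module of~$\Sp_4(p)$ modulo~$p$ (Corollary~\ref{M}).

The second application is topological. The connective $K$-theory spectrum $ku$ is filtered by the rank of vector spaces,
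$$*=F_0\longrightarrow F_1=\Sigma^\infty\mathbb{CP}^\infty_+\longrightarrow F_2\longrightarrow\cdots\longrightarrow ku\;.$$
Arone and Lesh~\cite{AL1,AL2} showed that $F_n/F_{n-1}$ is $p$-locally trivial unless $n$ is a power of~$p$. They conjectured in~\cite{AL2} that the complex formed by the remaining quotients is exact, in analogy with the Whitehead conjecture. We prove this. Complete all spectra at~$p$, and put
$$Q_k=\Sigma^{-k}(F_{p^k}/F_{p^k-1})\;,\qquad E_k=\Sigma^{-k}(ku/F_{p^k-1})\;,$$
so that $E_0=ku$ and there are cofibre sequences $E_{k+1}\to Q_k\to E_k$. Let $\widehat\Gamma_k$ be the compact group obtained from~$\Gamma_k$ by replacing $\mu$ by the circle.

\result{Theorem}\label{whitehead}
Let $p$ be any prime.
\begin{itemize}
\item[(a)] $Q_k$ is equivalent to the summand of $\Sigma^\infty B\widehat\Gamma_{k+}$ defined by the Steinberg module of~$\Sp_{2k}(p)$.
\item[(b)] Each map $\Omega^\infty Q_k\to\Omega^\infty E_k$ has a homotopy section. In particular, the sequence
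$\;\cdots\to\pi_*Q_2\to\pi_*Q_1\to\pi_*Q_0\to\pi_*ku\to0\;$ is exact.
\end{itemize}
\fresult

The case $k=0$ of~(b) is Segal's splitting theorem~\cite{Se}. Arone and Lesh also study a filtration of the map $ku\to H\Z$, which we do not consider.

The proof of Theorem~\ref{main} runs as follows. We start from a bar resolution of~$R_\mu$, made of modules equipped with chains of direct sum decompositions, and we filter it by dimension. Each layer is governed by the orbits of the automorphism group of a module~$V$ on the chains of decompositions of~$V$. Clifford theory shows that this orbit complex is acyclic unless the group acts on~$V$ through some~$\Gamma_k$. In that case, Witt's theorem identifies its homology with that of a quotient of the symplectic building.

Several of these ideas have earlier sources. The relevance of the groups $\widehat\Gamma_k$ and of symplectic buildings to decomposition spaces was discovered by Arone and Lesh~\cite{AL1,AL3}. Fixed points on these spaces are studied in~\cite{BJLSW}, and the analogous problem for partitions of a set in~\cite{ADL}. The rank filtration of the representation ring is studied in~\cite{HO}. Passing from Burnside modules to homotopy groups by means of the Segal conjecture follows Nishida's approach to Kuhn's theorem~\cite{Ni}.

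Theorems~\ref{main} and~\ref{whitehead} include the prime~2. However, the condition $|\mu|>2$ excludes the functor $R_\Q$ when $p=2$, and we prove nothing about it.

\section{Biset functors and inflation functors}

\noindent
We use the terminology of \cite[Section~2]{BT} for biset functors on $p$-groups, and we write $B_H$ for the functor $G\mapsto B(G\times H^{op})$ represented by~$H$. The letter $G$ always denotes a finite $p$-group.

If $\Gamma$ is a finite group, $A(G,\Gamma)$ is the Grothendieck group of the finite $(G,\Gamma)$-bisets on which $\Gamma$ acts freely. The basis element attached to $\varphi:T\to\Gamma$ is the biset $[T,\varphi]=G\times_T\Gamma$. An {\em inflation functor\/} is an additive functor on the subcategory of the biset category with these morphisms. It has all the operations of a biset functor except deflation. We write $A_\Gamma=A(-,\Gamma)$ and $\Z_pF=\Z_p\otimes F$. Projectivity of~$\Z_pF$ always refers to $\Z_p$-linear functors.

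For an inflation functor~$F$, put
$$F^\circ(G)=F(G)\Big/\sum_{T<G}\Ind_T^GF(T)\;,\qquad
\overline F(G)=F^\circ(G)\Big/\sum_{N\neq1}\Inf_{G/N}^GF^\circ(G/N)\;.$$
Both constructions are right exact in~$F$. The group $A_\Gamma^\circ(G)$ is free on the conjugacy classes of homomorphisms $G\to\Gamma$, and $\overline{A_\Gamma}(G)$ is free on the classes of injective ones.

\result{Lemma}\label{nakayama}
\begin{itemize}
\item[(a)] Let $Z$ be a bounded below complex of projective inflation functors. If $Z^\circ(G)$ is acyclic for every~$G$, then $Z$ is contractible.
\item[(b)] $\Z_pA_\Gamma$ is projective for every finite group~$\Gamma$.
\item[(c)] A projective biset functor is projective as an inflation functor.
\end{itemize}
\fresult

\pf (a) If $F^\circ=0$, then $F=0$, by induction on the order of the group. So the lowest differential of~$Z$ is surjective, hence split. We remove a contractible summand and repeat the argument.

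(b) Let $S$ be a Sylow $p$-subgroup of~$\Gamma$. The endomorphism $U\mapsto U\times_S\Gamma$ of~$A_\Gamma$ factors through~$A_S$. On $A_\Gamma^\circ(G)$, it multiplies the class of~$\varphi$ by the number of fixed points of~$\varphi(G)$ on~$\Gamma/S$, which is prime to~$p$. As in~(a), it is surjective on~$\Z_pA_\Gamma$. It is then bijective, because the evaluations are finitely generated. Thus $\Z_pA_\Gamma$ is a summand of~$\Z_pA_S$.

(c) Sorting the points of a biset by their stabilizer in~$H$ gives an isomorphism of inflation functors $B_H\cong\bigoplus_NA_{N_H(N)/N}$, where $N$ runs over the conjugacy classes of subgroups of~$H$.
\endpf

For a poset $\mathcal P$, let $\Ch(\mathcal P)$ be the augmented chain complex, graded so that a chain with $j\geq0$ elements has degree~$j$. If a group $H$ acts on~$\mathcal P$, the complex of coinvariants $\Ch(\mathcal P)_H$ has the orbits of chains as a basis. We often use the following standard fact. Let $f:\mathcal P\to\mathcal P$ be an equivariant order-preserving map such that either $f(x)\geq x$ for all~$x$, or $f(x)\leq x$ for all~$x$. Then $f$ is equivariantly chain homotopic to the identity, so that $\Ch(\mathcal P)_H\simeq\Ch(f(\mathcal P))_H$. The same holds relative to a subposet preserved by~$f$.

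\section{Decompositions of modules}

\noindent
In this section and the next, $\mu$ is finite. Choose a finite field~$\F$ whose multiplicative group has a Sylow $p$-subgroup of order~$|\mu|$, and identify this subgroup with~$\mu$. Brauer characters identify the Grothendieck group of $\F G$-modules with~$R_\mu(G)$.

A {\em decomposition\/} of an $\F G$-module~$V$ is a set of non-zero subspaces, called its parts, which are permuted by~$G$ and have direct sum~$V$. We write $\lambda\leq\nu$ if $\nu$ refines~$\lambda$. We call $\lambda$ {\em transitive\/} if $G$ is transitive on its parts.

For $j\geq-1$, let $\mathcal M_j(G)$ be the monoid, under direct sum, of isomorphism classes of modules equipped with decompositions $\lambda_0\leq\dots\leq\lambda_j$. Omitting or repeating $\lambda_i$ defines faces $d_i$ and degeneracies, so $\mathcal M_\bullet(G)$ is an augmented simplicial commutative monoid. Each $\mathcal M_j(G)$ is free. For $j\geq0$, its generators are the objects with $\lambda_0$ transitive. They are obtained by induction from the $G$-conjugacy classes of data
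$$[T;\,V;\,\lambda_1\leq\dots\leq\lambda_j]\;,$$
where $T\leq G$ and $V$ is a non-zero $\F T$-module with a chain of decompositions. We call $\dim V$ the {\em rank\/} of the generator.

Let $\CC(G)$ be the normalized chain complex of the group completion of $\mathcal M_\bullet(G)$. It has as a basis the generators with $\{V\}<\lambda_1<\dots<\lambda_j$, and $\CC$ is a complex of inflation functors. We have $\CC_j=\bigoplus A_\Gamma$, where $\Gamma$ runs over the stabilizers in the groups $\GL_n(\F)$ of representatives of the orbits of such chains of decompositions of~$\F^n$.

\result{Proposition}\label{bar}
The augmented complex $\CC\to R_\mu\to0$ is exact.
\fresult

\pf Inserting the decomposition $\{V\}$ at the beginning of a chain is an extra degeneracy for the underlying simplicial set. So $\mathcal M_\bullet(G)\to\mathcal M_{-1}(G)$ is a weak equivalence, and it induces a weak equivalence of classifying spaces. For a free commutative monoid~$\mathcal M$, the map $B\mathcal M\to B\mathcal M^{gp}$ is a weak equivalence. Applying this in each degree shows that $B\mathcal M_\bullet(G)^{gp}\to BR_\mu(G)$ is a weak equivalence. The result follows on taking homotopy groups.
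\endpf

The face $d_0$ replaces $V$ by the parts of~$\lambda_1$, one for each $T$-orbit, so it lowers the rank. The other faces preserve the rank. Thus the generators of rank~$\leq n$ span a subcomplex~$\CC^{\leq n}$, and $d_0$ vanishes on the bounded complex $\CC^{(n)}=\CC^{\leq n}/\CC^{\leq n-1}$. Let $\Delta(V)$ be the poset of decompositions of~$V$ with at least two parts. Then
$$\CC^{(n)\circ}(G)=\bigoplus_V\mathcal D(V)\;,\qquad\text{where}\quad\mathcal D(V)=\Ch(\Delta(V))_{\Aut_G(V)}$$
and $V$ runs over the isomorphism classes of $\F G$-modules of dimension~$n$.

Call a decomposition {\em simple\/} if it is transitive and each part is a simple module for its stabilizer. A refinement of a simple decomposition is simple. Call a chain simple if its last term is simple, the last term of the empty chain being~$\{V\}$. The non-simple chains span a subcomplex of~$\mathcal D(V)$, and we let $\mathcal T(V)$ be the quotient.

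\result{Lemma}\label{simple}
The map $\mathcal D(V)\to\mathcal T(V)$ is a quasi-isomorphism.
\fresult

\pf In any chain, the transitive terms form an initial segment~$\tau$. Filter the kernel by the length of~$\tau$. The associated graded complex is a direct sum over the orbits of non-simple chains~$\tau$ of transitive decompositions. Fix one, with last term~$\lambda$ and stabilizer~$H$ in~$\Aut_G(V)$. Let $S$ be a part of~$\lambda$, with stabilizer~$T$ in~$G$. The corresponding summand is a shift of $\Ch(\mathcal N)_H$, where $\mathcal N$ is the poset of non-transitive decompositions of the $\F T$-module~$S$.

Adding up the parts in each $T$-orbit retracts $\mathcal N$ onto the poset~$\mathcal N'$ of decompositions of~$S$ into at least two submodules. This is not empty, because $S$ is not simple. A chain in~$\mathcal N'$ whose last term does not consist of simple modules can be extended by a decomposition into simple modules. By the Krull--Schmidt theorem, the extended chain is unique up to~$\Aut_T(S)\leq H$. Extending such chains, with the usual sign, and sending the others to zero is a contraction of~$\Ch(\mathcal N')_H$.
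\endpf

These complexes do not change if we replace $G$ by the group generated by its image in~$\GL(V)$ and the scalars~$\mu$. So we may assume that $\mu\leq G\leq\GL(V)$. Let $\Phi$ be the Frattini subgroup of~$G$.

\result{Lemma}\label{criterion}
Let $G_1\geq\mu$ be a maximal subgroup of~$G$. Suppose that, whenever $\mu\Phi\leq T\leq G$ and $T\not\leq G_1$, every simple $\F(T\cap G_1)$-module occurring in~$V$ induces to a simple $\F T$-module. Then $\mathcal T(V)$ is acyclic. It is also acyclic if $V$ is not induced from a simple module of any subgroup containing~$\mu\Phi$.
\fresult

\pf Consider the pairs $(T,S)$, where $\mu\leq T<G$ and $S$ is an isomorphism class of $\F T$-modules with $\Ind_T^GS\cong V$. They form a poset under induction. The complex $\mathcal T(V)$ has as a basis the $G$-orbits of chains in this poset whose smallest module is simple, the empty chain being included if $V$ is simple. The map $(T,S)\mapsto(T\Phi,\Ind_T^{T\Phi}S)$ is an equivariant retraction and it preserves the non-simple pairs. So we may restrict to the lattice $\mathcal P$ of subgroups containing~$\mu\Phi$. This proves the last assertion.

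All members of $\mathcal P$ are normal. For $T\in\mathcal P$, let $\Psi(T)$ be the free abelian group on the $G$-conjugacy classes of simple $\F T$-modules which induce to~$V$. We make $\Psi$ a covariant functor on~$\mathcal P$ by sending a module to its induced module if this is simple, and to zero otherwise. Our complex is now the mapping cone of
$$\mathop{\rm hocolim}_{T\in\mathcal P\setminus\{G\}}\Psi(T)\longrightarrow\Psi(G)\;.$$
By the assumption and Clifford's theorem, $\Psi(T\cap G_1)\to\Psi(T)$ is an isomorphism for every $T\in\mathcal P$. The map $T\mapsto T\cap G_1$ from $\mathcal P\setminus\{G\}$ to the interval $[\mu\Phi,G_1]$ has a left adjoint, so it is cofinal. Hence the homotopy colimit is~$\Psi(G_1)$, which maps isomorphically to~$\Psi(G)$.
\endpf

\section{Extraspecial groups and buildings}

\noindent
We say that a group~$G$ with central subgroup~$\mu$ is {\em of Heisenberg type\/} if $G/\mu$ is elementary abelian and every coset of~$\mu$ contains an element~$x$ with $x^p=1$. Commutators then define an alternating form on~$G/\mu$. When $G/\mu$ is elementary abelian, the $p$-th power induces a homomorphism $G/\mu\to\mu/\mu^p$, because $|\mu|>2$. So the condition on cosets need only be checked on generators. The group $\Gamma_k$ is of Heisenberg type, and $W_k=\Gamma_k/\mu$ is a symplectic space of dimension~$2k$. We write $\widetilde I$ for the inverse image in~$\Gamma_k$ of a subspace $I\leq W_k$. We collect some well known facts.

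\result{Lemma}\label{heis}
\begin{itemize}
\item[(a)] A group of Heisenberg type with centre~$\mu$ is isomorphic to some~$\Gamma_k$, by an isomorphism which is the identity on~$\mu$.
\item[(b)] For a group of Heisenberg type, the simple modules on which $\mu\leq\F^\times$ acts by the natural scalars are absolutely simple, and they are determined by their central characters. For $\Gamma_k$ there is only one, say~$\rho_k$. It is faithful, of dimension~$p^k$.
\item[(c)] Let $\Aut_\mu(\Gamma_k)$ be the group of automorphisms which are the identity on~$\mu$. Its elements are induced by elements of~$\GL(\rho_k)$, and its quotient by the inner automorphisms is~$\Sp(W_k)$.
\item[(d)] Two embeddings $G\to\Gamma_k$ which are the identity on~$\mu$ differ by an element of~$\Aut_\mu(\Gamma_k)$. If they agree modulo~$\mu$, they differ by an inner automorphism.
\end{itemize}
\fresult

\pf A symplectic basis lifts to elements of order~$p$, and these give a presentation of the group over~$\mu$. This proves~(a) and the surjectivity onto~$\Sp(W_k)$. Any group of Heisenberg type is the direct product of some $\Gamma_k$ and an elementary abelian group, which gives~(b). The uniqueness of~$\rho_k$ gives the first part of~(c). Two embeddings which agree modulo~$\mu$ differ by a homomorphism $G/\mu\to\mu$, and this is the commutator with an element of~$\Gamma_k$. The rest follows from Witt's theorem.
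\endpf

We view $\Gamma_k$ as a subgroup of~$\GL(\rho_k)$. Let $\mathcal I_k$ be the poset of non-zero totally isotropic subspaces of~$W_k$, that is, the building of~$\Sp(W_k)$. For $I\in\mathcal I_k$, the eigenspaces of the abelian group~$\widetilde I$ form a transitive decomposition~$\lambda_I$ of~$\rho_k$. Each part has stabilizer~$\widetilde{I^\perp}$, which acts on it through $\Gamma_{k-\dim I}$ as $\rho_{k-\dim I}$. We put $\lambda_0=\{\rho_k\}$. The map $I\mapsto\lambda_I$ is strictly order-preserving and is compatible with~$\Aut_\mu(\Gamma_k)$.

\result{Lemma}\label{embed}
Let $\mu\leq G\leq\GL(V)$ with $G$ of Heisenberg type, and let $\lambda$ be a simple decomposition of~$V$. Then there is a linear isomorphism $t:V\to\rho_k$, for some~$k$, such that $tGt^{-1}\leq\Gamma_k$ and $t\lambda=\lambda_I$ for some totally isotropic~$I$. If $V=\rho_k$ and $G\leq\Gamma_k$, we can choose $t\in\Aut_G(V)$.
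\fresult

\pf Let $S$ be a part of~$\lambda$. Its stabilizer~$T$ contains~$\mu$, so $G/T$ is elementary abelian. For $\chi\in\Hom(G/T,\mu)$, let $t_\chi$ act on each part~$gS$ as the scalar~$\chi(g)$. These operators satisfy $t_\chi^p=1$ and commute with~$G$ up to elements of~$\mu$. Together with~$G$, they generate a group~$G^+$ of Heisenberg type. A $G^+$-submodule of~$V$ is the sum of its intersections with the parts of~$\lambda$, so $V$ is a simple $\F G^+$-module. By Lemma~\ref{heis}(b), the centre of~$G^+$ is~$\mu$. Hence there is an isomorphism $t:V\to\rho_k$ which conjugates $G^+$ to~$\Gamma_k$. We take for~$I$ the image of the group of all~$t_\chi$. The last assertion follows from Lemma~\ref{heis}(c) and~(d).
\endpf

The next two propositions compute the homology of every complex~$\mathcal D(V)$.

\result{Proposition}\label{acyclic}
Let $\mu\leq G\leq\GL(V)$. If $\mathcal D(V)$ is not acyclic, then some linear isomorphism $V\to\rho_k$ conjugates $G$ into~$\Gamma_k$.
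\fresult

\pf By Lemmas~\ref{simple} and~\ref{criterion}, $V$ is induced from a simple module of a subgroup containing~$\mu\Phi$. In view of Lemma~\ref{embed}, it suffices to show that $G$ is of Heisenberg type.

{\em Step 1: $\Phi$ is cyclic.} The simple constituents of the restriction of~$V$ to~$\Phi$ are conjugate under~$G$. Suppose that they are not all isomorphic. Their common inertia group contains~$\mu\Phi$ and lies in a maximal subgroup~$G_1$. If $T\geq\mu\Phi$ and $T\not\leq G_1$, then no simple $\F(T\cap G_1)$-module occurring in~$V$ is $T$-stable. So Lemma~\ref{criterion} applies, a contradiction. Thus $V$ is a multiple of a faithful simple $\F\Phi$-module, and the centre of~$\Phi$ is cyclic. By a theorem of Hobby~\cite{Ho}, the Frattini subgroup of a $p$-group is cyclic if its centre is cyclic.

It follows that $\Phi$ spans a field~$\F'$ in ${\rm End}(V)$. The group $Z=\mu\Phi\leq\F'^\times$ is cyclic. Since $|\mu|>2$, we have $[\F':\F]=|Z:\mu|$, and $Z$ is the Sylow $p$-subgroup of~$\F'^\times$.

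{\em Step 2: $\Phi$ is central.} Suppose not, so that $|\Phi|\geq p^2$. Put $e=p$ if $p$ is odd and $e=4$ if $p=2$. The subgroup of order~$e$ of~$\Phi$ lies in~$\mu$, so it is central. Let $Y$ be any cyclic subgroup of~$G$ containing~$\Phi$. Then $G/C_G(Y)$ is elementary abelian, and it lies in the cyclic group of the automorphisms $y\mapsto y^r$ with $r\equiv1\pmod e$. So it has order at most~$p$, and $G$ centralizes~$Y^p$.

In particular, $\Phi^p$ is central and $\Phi$ is not generated by a $p$-th power. So all $p$-th powers are central, and $\Phi$ is generated by a commutator~$[y,w]$. For some $r\equiv1\pmod e$, we get
$$1=[y,w^p]=[y,w]^{1+r+\dots+r^{p-1}}\;.$$
The exponent is not divisible by~$p^2$, so $|\Phi|\leq p$. This is a contradiction.

{\em Step 3: the power map.} By Step~2, commutators are central of order dividing~$p$, and $g\mapsto g^p$ defines a homomorphism $\pi:G\to Z/Z^p$. If $\pi$ is trivial, then $Z=\mu Z^p$. Hence $Z=\mu$ and $G$ is of Heisenberg type, as required.

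Otherwise $G_1=\ker\pi$ is a maximal subgroup containing~$Z$, and we obtain a contradiction by checking the assumption of Lemma~\ref{criterion}. Let $Z\leq T\not\leq G_1$, put $T_1=T\cap G_1$, and let $S$ be a simple $\F T_1$-module occurring in~$V$. It is a vector space over~$\F'$. Lemma~\ref{heis}(b) applies to~$T_1$, with $(\F',Z)$ in place of $(\F,\mu)$, so the endomorphism ring of~$S$ is~$\F'$. Choose $t\in T\setminus T_1$. If $t$ does not centralize the centre of~$T_1$, it moves the central character of~$S$, and $\Ind_{T_1}^TS$ is simple. If it does, then it induces an inner automorphism of~$T_1$, and we may choose $t$ central in~$T$. Now $t^p$ generates~$Z$, so it is not a $p$-th power in~$\F'$. Thus $\F''=\F'[x]/(x^p-t^p)$ is a field, and $\Ind_{T_1}^TS=\F''\otimes_{\F'}S$ is again simple.
\endpf

\result{Proposition}\label{building}
Let $\mu\leq G\leq\Gamma_k$ and $V=\rho_k$. Let $H$ be the pointwise stabilizer of $U=G/\mu$ in~$\Sp(W_k)$. Then $I\mapsto\lambda_I$ induces a quasi-isomorphism
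$\;\Ch(\mathcal I_k)_H\to\mathcal D(V)$.
\fresult

\pf The map is well defined, because each element of~$H$ is induced by an element of~$\Aut_G(V)$, by Lemma~\ref{heis}. By Lemma~\ref{simple}, it suffices to consider its composite~$f$ with $\mathcal D(V)\to\mathcal T(V)$.

The decomposition $\lambda_I$ is transitive for~$G$ if and only if $U+I^\perp=W_k$. Its parts are simple for their stabilizer if and only if $U\cap I^\perp$ maps onto $I^\perp/I$. Indeed, a subgroup of~$\Gamma_l$ with proper image in~$W_l$ commutes with a non-scalar element of order~$p$, so it acts reducibly on~$\rho_l$. Therefore $\lambda_I$ is simple if and only if
$$U+I=W_k\;,\qquad\text{that is,}\qquad U^\perp\cap I^\perp=0\;.$$
Call such an~$I$ {\em good}, and call a chain good if its last term is good. The last term of the empty chain is~$0$.

We claim that $f$ maps the orbits of good chains bijectively to the basis of~$\mathcal T(V)$. For good~$I$, the pairing between $I$ and $U/(U\cap I^\perp)$ is perfect. So the subspaces $J\leq I$ correspond bijectively to the decompositions coarser than~$\lambda_I$, and $J$ is determined by $U\cap J^\perp$. Surjectivity now follows from Lemma~\ref{embed}. For injectivity, let two good chains, ending with $I$ and~$I'$, have the same image. The stabilizers of the parts agree, so $U\cap I^\perp=U\cap I'^\perp$. The two pairings with~$U$ give an isomorphism $i\mapsto i'$ from $I$ to~$I'$, which matches the two chains. The forms induced on the external sums $U\oplus I$ and $U\oplus I'$ then correspond, and in both cases $W_k$ is the quotient by the radical. So $u+i\mapsto u+i'$ is a well defined element of~$H$. This proves the claim.

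The kernel of~$f$ is therefore spanned by the orbits of the chains which are not good. Filter it by the length of the initial segment~$\tau$ formed by the terms which meet $U^\perp$ trivially. Fix~$\tau$, with last term~$I$ and stabilizer~$H_\tau$, and put $U'=U^\perp\cap I^\perp$. If $U'=0$, then $\tau$ is good and no totally isotropic $J\geq I$ meets~$U^\perp$, so $\tau$ contributes nothing. Otherwise it contributes a shift of $\Ch(\mathcal J)_{H_\tau}$, where
$$\mathcal J=\{J\in\mathcal I_k\mid J>I,\ J\cap U^\perp\neq0\}\;.$$
The map $J\mapsto I+(J\cap U^\perp)$ retracts $\mathcal J$ onto a copy of the poset $\mathcal J'$ of non-zero totally isotropic subspaces of~$U'$. If $U'$ has a non-zero radical~$N$, then $J\leq J+N\geq N$ is an equivariant contraction of~$\mathcal J'$. If $U'$ is non-degenerate, then $\Sp(U')\leq H_\tau$, since $U+I\leq U'^\perp$. This group is transitive on the flags of each type in~$\mathcal J'$, so $\Ch(\mathcal J')_{H_\tau}$ is the augmented chain complex of a non-empty simplex. In both cases it is acyclic.
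\endpf

\section{The main result}\label{secmain}

\noindent
Recall that the homology of $\Ch(\mathcal I_k)$ is the module~$\St_k$, in the top degree~$k$, and that it is generated by the classes of apartments (Solomon--Tits). Moreover, $\Z_p\St_k$ is a projective $\Z_p\Sp(W_k)$-module, and its inclusion in $\Z_p\Ch(\mathcal I_k)$ is an equivariant chain homotopy equivalence. The last fact holds because, by Webb's theorem~\cite{We}, $\Z_p\Ch(\mathcal I_k)$ is equivariantly homotopy equivalent to a bounded complex of projective modules. In particular, $P_k$ is a projective inflation functor when $\mu$ is finite.

We now define the differentials. Sorting flags by their first term, we write $c\in\St_k$ as $\sum_L(L,c_L)$, where $L$ runs over the lines of~$W_k$. Each $c_L$ lies in the Steinberg module of~$L^\perp/L$. Choose a surjection $\pi_L:\widetilde{L^\perp}\to\Gamma_{k-1}$ which is the identity on~$\mu$ and maps $\widetilde L$ onto~$\mu$. It identifies $L^\perp/L$ with~$W_{k-1}$. Define $d:P_k\to P_{k-1}$ by
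$$d(x\otimes c)=\sum_L\big(x\circ[\widetilde{L^\perp},\pi_L]\big)\otimes\pi_L(c_L)\;.$$
The possible kernels of $\pi_L$ are conjugate in~$\Gamma_k$, so the result does not depend on the choices. The augmentation $P_0\to\Z_pR_\mu$ sends $[T,\varphi]$ to $\Ind_T^G\varphi$.

For finite~$\mu$, there is also a natural map
$$\theta:\big(A_{\Gamma_k}\otimes\Ch(\mathcal I_k)\big)_{\Sp(W_k)}\longrightarrow\CC^{(p^k)}\;,$$
which sends $[T,\varphi]\otimes(I_1<\dots<I_j)$ to $[T;\varphi^*\rho_k;\lambda_{I_1}<\dots<\lambda_{I_j}]$.

\result{Theorem}\label{layers}
Let $\mu$ be finite. If $n$ is not a power of~$p$, then $\Z_p\CC^{(n)}$ is contractible. If $n=p^k$, then $\theta$ induces a homotopy equivalence from $P_k$, placed in degree~$k$, to $\Z_p\CC^{(n)}$.
\fresult

\pf By Lemma~\ref{nakayama}, it suffices to prove the corresponding statements on homology after applying $F\mapsto F^\circ(G)$. If $n$ is not a power of~$p$, we apply Proposition~\ref{acyclic}.

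Let $n=p^k$. The source of~$\theta$, tensored with~$\Z_p$, is homotopy equivalent to~$P_k$ in degree~$k$. So we have to show that
$$\theta^\circ(G):\ \bigoplus_\varphi\Ch(\mathcal I_k)_{H_\varphi}\longrightarrow\bigoplus_V\mathcal D(V)$$
is a quasi-isomorphism. Here $\varphi$ runs over the orbits of $\Aut_\mu(\Gamma_k)$ on $\Hom(G,\Gamma_k)$, and $H_\varphi$ is the stabilizer in $\Sp(W_k)$ of the conjugacy class of~$\varphi$. By Lemma~\ref{heis}(d), $H_\varphi$ is the pointwise stabilizer of $\varphi(G)\mu/\mu$, and distinct orbits give non-isomorphic modules~$\varphi^*\rho_k$. The summand indexed by~$\varphi$ maps quasi-isomorphically to $\mathcal D(\varphi^*\rho_k)$, by Proposition~\ref{building}. The remaining summands $\mathcal D(V)$ are acyclic, by Proposition~\ref{acyclic}.
\endpf

\noindent{\bf Proof of Theorem~\ref{main}.}
First let $\mu$ be finite. The formula for~$\theta$ defines maps $P_k\to\Z_p\CC_k$, which are injective by Theorem~\ref{layers}. On their images, the differential of~$\CC$ reduces to~$d_0$, because $\St_k$ consists of cycles. For a flag which begins with~$L$, the face $d_0$ passes to a part of~$\lambda_L$. This part has stabilizer~$\widetilde{L^\perp}$, and we may take it to be~$\pi_L^*\rho_{k-1}$. The decomposition~$\lambda_I$ induces $\lambda_{I/L}$ on it. Thus $d_0\theta=\theta d$, and $(P_\bullet,d)$ is a subcomplex of~$\Z_p\CC$. By Theorem~\ref{layers}, the inclusion is a quasi-isomorphism on each layer of the rank filtration, hence a quasi-isomorphism. We conclude by Proposition~\ref{bar}.

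If $\mu$ is infinite, the sequence is the direct limit of those attached to the finite subgroups of~$\mu$.
\endpf

\result{Example}
{\rm Let $p$ be odd, $|\mu|=p$, and $G=C_p^2$. Then $P_k(G)=0$ for $k\geq3$, and the terms $P_2(G)$, $P_1(G)$, $P_0(G)$ and $\Z_pR_\mu(G)$ have ranks $p$, $(p+1)^2$, $2p^2+p+1$ and~$p^2$.}
\fresult

\result{Corollary}\label{rational}
If $p$ is odd, the inflation functor $\Z_pR_\Q$ has a projective resolution with terms
$P^\Q_k=(\Z_pA_{X_k}\otimes\St_k)_{\Out(X_k)}$ and differentials given by the formula above.
\fresult

\pf Take $|\mu|=p$, so that $\Gamma_k=X_k$. The quotient $\Out(X_k)/\Sp(W_k)=\Aut(\mu)$ acts on~$P_k$. This action commutes with~$d$ and induces the Galois action on~$R_\mu$. Since $|\Aut(\mu)|=p-1$, taking coinvariants is exact and agrees with taking invariants. The invariants of~$R_\mu$ form~$R_\Q$, because Schur indices of $p$-groups are trivial for odd~$p$.
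\endpf

\section{Limits and the Dade functor}

\noindent
In this section, $p$ is odd. For a biset functor~$F$, let $H_i(G,F)$ be the left derived functors of $F\mapsto\overline F(G)$. By Lemma~\ref{nakayama}(c), they can be computed from a resolution by projective inflation functors. Dually, let $H^i(G,F)$ be the right derived functors of the intersection of the kernels of all deflation--restriction maps from $F(G)$ to proper sections. If $J$ is a divisible group, the dual functor $\Hom(F,J)$ satisfies
$$H^i\big(G,\Hom(F,J)\big)\cong\Hom\big(H_i(G,F),J\big)\;.$$

\result{Lemma}\label{kan}
Let $n\geq1$ and let $F$ be a biset functor.
\begin{itemize}
\item[(a)] We have $H_i(G,F)=0$ for all $i\leq n$ and all $G\notin\Y$ if and only if $\LY\OY F\to F$ is an isomorphism and $L_i\LY(\OY F)=0$ for $0<i<n$.
\item[(b)] We have $H^i(G,F)=0$ for all $i\leq n$ and all $G\notin\Y$ if and only if $F\to\RY\OY F$ is an isomorphism and $R^i\RY(\OY F)=0$ for $0<i<n$.
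\end{itemize}
\fresult

\pf (a) Call a functor {\em $\Y$-free\/} if it is a direct sum of functors $B_H$ with $H\in\Y$. A functor~$F'$ is a quotient of a $\Y$-free functor if and only if $\overline{F'}(G)=0$ for all $G\notin\Y$. By dimension shifting, the first condition is therefore equivalent to the existence of an exact sequence $Y_n\to\dots\to Y_0\to F\to0$ with $\Y$-free terms. Now $\OY$ and $\LY$ restrict to inverse equivalences between the $\Y$-free functors and the direct sums of representable functors on~$\Y$. So the image of such a sequence under~$\OY$ is the beginning of a projective resolution, and the second condition follows. Conversely, if the second condition holds, we obtain such a sequence by applying $\LY$ to a resolution of~$\OY F$ by sums of representable functors.

(b) The proof is dual, using products of the injective functors $\Hom(B_H,\Q/\Z)$.
\endpf

Let $E$ be the quotient of~$B$ in which a $G$-set is replaced by its cardinality modulo~2. This is a biset functor because $p$ is odd, and $E(G)=\Z/2\Z$ for every~$G$.

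\result{Proposition}\label{homology}
Let $G\neq1$ and $n\geq0$.
\begin{itemize}
\item[(a)] $H_n(G,E)=0$ unless $G\cong C_p^n$, and $H_n(G,R_\Q)[1/p]=0$ unless $G\cong C_p^{n+1}$.
\item[(b)] $H_n(G,R_\Q)=0$ unless $G$ is isomorphic to a subgroup of~$X_n$.
\item[(c)] If $n\geq1$, then $H_n(X_n,R_\Q)\cong\St_n/p\St_n$.
\end{itemize}
\fresult

\pf (a) Invert~$p$. Then $F^\circ(G)$ is the image of the primitive idempotent $e_G^G$ of the Burnside ring, so it is exact in~$F$. Consider the complex with terms
$$\bigoplus_{1=N_0<N_1<\dots<N_j}F^\circ(G/N_j)\;,$$
where the $N_i$ are normal in~$G$. It is exact in~$F$, and its homology in degree zero is~$\overline F(G)$. For $F=A_H$, it is the sum over the classes of homomorphisms $\varphi:G\to H$ of the complexes $\Ch(\{N\mid1<N\leq\ker\varphi\})$, which have no homology in positive degrees. So it computes $H_*(G,F)$.

Put $r=0$ for $F=E$ and $r=1$ for $F=R_\Q[1/p]$. Then $F^\circ$ is constant on the groups generated by $r$ elements and zero on the others. Let $\mathcal N$ be the poset of normal subgroups $N\neq1$ such that $G/N$ needs more than $r$ generators. The poset of all non-trivial normal subgroups is contractible. So our complex is acyclic if $G$ is generated by $r$ elements, and otherwise its $n$-th homology is that of $\Ch(\mathcal N)$ in degree $n-1$, with constant coefficients. If $\Phi\neq1$, then $N\leq N\Phi\geq\Phi$ contracts~$\mathcal N$. If $G=C_p^t$, then $\mathcal N$ consists of the subspaces of dimensions $1,\dots,t-r-1$. It is a truncation of a geometric lattice, so $\Ch(\mathcal N)$ has homology only in degree $t-r-1$.

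(b) By Corollary~\ref{rational}, $\Z_p\otimes H_*(G,R_\Q)$ is the homology of $\overline{P^\Q_\bullet}(G)$, and $\overline{P^\Q_n}(G)=0$ unless $G$ embeds in~$X_n$. Since $C_p^{n+1}$ embeds in~$X_n$, the result follows from~(a).

(c) By~(a), the group is $p$-torsion, so it is the cokernel of $d:\overline{P^\Q_{n+1}}(X_n)\to\overline{P^\Q_n}(X_n)$. The target is $\Z_p\St_n$. View $X_{n+1}$ as the central product of $X_n$ and~$X_1$, so that $W_{n+1}=W_n\perp W_1$. By Lemma~\ref{heis}(d), the source is spanned by the elements $[X_n,\iota]\otimes c$, where $\iota$ is the inclusion. The product $[X_n,\iota]\circ[\widetilde{L^\perp},\pi_L]$ is induced from a proper subgroup unless $L\leq W_1$. In that case we take $\pi_L$ to be the identity on~$X_n$, and the product is $p\,[X_n,\Id]$. Hence
$$d([X_n,\iota]\otimes c)=p\sum_{L\leq W_1}c_L\;.$$
It remains to see that these sums span~$\St_n$. Let $(e_i,f_i)$ be any symplectic basis of~$W_n$ and let $(e,f)$ be one of~$W_1$. Let $c$ be the class of the apartment of the symplectic basis $(e,f+e_1)$, $(e_1,f_1+e)$, $(e_2,f_2),\dots,(e_n,f_n)$. Its only line in~$W_1$ is $L=\langle e\rangle$, and $c_L$ is, up to sign, the class of the apartment of the basis $(e_i,f_i)$.
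\endpf

We need the following description of the Dade functor. By~\cite{Bo} and~\cite{BY}, there is an exact sequence of biset functors
$$0\longrightarrow C_b\longrightarrow B^*\longrightarrow D\longrightarrow0\;,$$
where $C_b$ is the functor of Borel--Smith functions. For odd~$p$, these are the functions on conjugacy classes of subgroups which are constant modulo~2 and vanish on the Brauer relations coming from sections isomorphic to~$C_p^2$. These relations span a subgroup containing~$pK$, by \cite[Theorem~2.1]{BT}. So $C_b$ consists of the elements of $R_\Q^*$ which are constant modulo~2, and there is an exact sequence
$$0\longrightarrow R_\Q^*\stackrel{2}{\longrightarrow}C_b\longrightarrow\Hom(E,\Q/\Z)\longrightarrow0\;.$$

\noindent{\bf Proof of Theorem~\ref{dade}.}
Let $G\neq1$. Since $B$ is projective and $\overline B(G)=0$, we have $H_*(G,B)=0$. Hence $H_i(G,K)\cong H_{i+1}(G,R_\Q)$. The equivalence of (a) and~(c) now follows from Proposition~\ref{homology} and Lemma~\ref{kan}(a).

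If $F$ has free evaluations, there is an exact sequence
$$0\longrightarrow F^*\longrightarrow\Hom(F,\Q)\longrightarrow\Hom(F,\Q/\Z)\longrightarrow0\;.$$
For $F=B$ it gives $H^*(G,B^*)=0$, and so $H^i(G,D)\cong H^{i+1}(G,C_b)$. Now use it for $F=R_\Q$, together with the second sequence above. We find that $H^i(G,D)$ vanishes if the three groups
$$H_i(G,R_\Q)\;,\qquad\Q\otimes H_{i+1}(G,R_\Q)\;,\qquad H_{i+1}(G,E)$$
vanish. By Proposition~\ref{homology}, $H^i(G,D)=0$ unless $G$ embeds in~$X_i$ or is isomorphic to $C_p^{i+1}$ or $C_p^{i+2}$. For $i\leq n$ and $n\geq2$, all these groups are subquotients of~$X_n$. For $G=X_n$, the same sequences give
$$H^n(X_n,D)\cong\Hom(\St_n/p\St_n,\Q/\Z)\neq0\;.$$
The equivalence of (a) and~(b) follows from Lemma~\ref{kan}(b).
\endpf

\result{Remark}
{\rm For $i\leq1$, the groups found in this proof are the subgroups of~$X_1$ and of~$C_p^3$. So Lemma~\ref{kan}(b) with $n=1$ gives \cite[Theorem~1.1]{BT}.}
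\fresult

\result{Corollary}\label{M}
Let $\mathcal X$ consist of the elementary abelian $p$-groups and~$X_1$, and let $M$ be the kernel of $\mathcal L_{\mathcal X}\mathcal O_{\mathcal X}K\to K$. Then $M$ is generated by its values at $X_1\times C_p$ and~$X_2$, and $\overline M(X_2)\cong\St_2/p\St_2$ has order~$p^{p^4}$.
\fresult

\pf The functor $M$ vanishes on~$\mathcal X$. Let $G\notin\mathcal X$. Then $\overline K(G)=0$ by Proposition~\ref{homology}, so the counit is surjective. The functor $\mathcal L_{\mathcal X}\mathcal O_{\mathcal X}K$ has a presentation by $\mathcal X$-free functors, so its groups $H_0$ and $H_1$ vanish at~$G$. Therefore $\overline M(G)\cong H_1(G,K)\cong H_2(G,R_\Q)$, and we apply Proposition~\ref{homology} again.
\endpf

\section{Connective $K$-theory}

\noindent
In this section, $p$ is any prime and $\mu$ is the group of all roots of unity of $p$-power order. So $R_\mu=R$ is the complex character ring. We define $\CC$ as in Section~3, using unitary representations and orthogonal decompositions. The groups~$\Gamma$ in the formula $\CC_j=\bigoplus A_\Gamma$ are now compact Lie groups.

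A basis element of~$\CC(G)$ is described by a tower of $G$-sets together with characters of the point stabilizers. Hence, by means of Brauer characters, the filtered complex~$\CC$ is the direct limit of the complexes attached to an increasing sequence of finite fields. Similarly $A_{\widehat\Gamma_k}=A_{\Gamma_k}$ is the direct limit of the functors attached to the finite subgroups of~$\mu$. So Proposition~\ref{bar} still holds, and Theorem~\ref{layers} holds with quasi-isomorphisms in place of homotopy equivalences. It follows that
$$\Z_p\CC^{\leq p^k}\longrightarrow\Z_pR\longrightarrow0\quad\text{is exact in degrees}\ <k\;,\leqno(*)$$
where $\Z_pR$ has degree~$-1$. Indeed, the homology of $\Z_p\CC/\Z_p\CC^{\leq p^k}$ lies in degrees~$>k$.

All spectra are completed at~$p$. We identify a pointed space with its suspension spectrum, and $[Y,Z]$ denotes stable homotopy classes. We use two known calculations. For a finite $p$-group~$G$ and a compact Lie group~$\Gamma$, the natural maps
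$$\Z_pA(G,\Gamma)\longrightarrow[BG_+,B\Gamma_+]\qquad\text{and}\qquad\Z_pR(G)\longrightarrow[BG_+,ku]$$
are isomorphisms. The first statement is the form of the Segal conjecture proved in~\cite{MSZ} from Carlsson's theorem, and the second is Atiyah's theorem~\cite{At}.

Let us recall the definition of the rank filtration~\cite{AL2}. Let $\mathcal V$ be a non-unital $E_\infty$-space with an additive rank function taking positive integer values. We denote by $F_m(\mathcal V)$ the spectrum associated with the Segal $\Gamma$-space which sends a finite set to the space of families of points of $\mathcal V\sqcup*$, indexed by this set, of total rank~$\leq m$. The spectrum $F_m$ of the introduction corresponds to $\mathcal V=\coprod_{n\geq1}BU(n)$.

\result{Lemma}\label{model}
$F_m$ is the realization of a simplicial spectrum $Z^{\leq m}_\bullet$, compatibly with the maps $F_m\to F_{m+1}\to ku$. Its normalized complex in the homotopy category is bounded, with terms finite wedges of spectra~$B\Gamma_+$. Applying $[BG_+,-]$ to this complex, augmented to~$ku$, gives $\Z_p\CC^{\leq m}(G)\to\Z_pR(G)$.
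\fresult

\pf Let $\mathbb TY=\coprod_{r\geq1}(Y^r)_{h\Sigma_r}$ be the free non-unital $E_\infty$-space on a space~$Y$ with a rank function. We have $F_m(\mathbb TY)\simeq Y^{\leq m}_+$. Indeed, filter the $\Gamma$-space by the number~$r$ of points of~$Y$. The $r$-th quotient takes an $(rn-1)$-connected value on~$S^n$, so its spectrum is trivial for $r\geq2$. The functor $F_m(-)$ commutes with realizations. Applying it to the bar resolution $\mathbb T^{\bullet+1}\mathcal V\to\mathcal V$ gives the required simplicial spectrum, with $Z_j^{\leq m}=(\mathbb T^j\mathcal V)^{\leq m}_+$.

The space $\mathbb T^j\mathcal V$ classifies non-zero Hermitian spaces with a chain of $j$ orthogonal decompositions. So it is the disjoint union of the classifying spaces of their automorphism groups. The non-degenerate components correspond to the strict chains which define~$\CC_j$. Finally, classifying maps give an additive map from $\mathcal M_j(G)$ to $[BG_+,(\mathbb T^j\mathcal V)_+]$, compatible with faces, degeneracies and augmentation. On the summands of rank~$\leq m$, it induces the isomorphisms of the Segal conjecture.
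\endpf

The following lemma is a version of Nishida's argument~\cite{Ni}.

\result{Lemma}\label{nishida}
Let $\cdots\to Y_1\to Y_0\to Y_{-1}\to0$ be a complex in the homotopy category. Assume that each term is either $ku$ or a retract of a finite wedge of spectra $B\Gamma_+$, with $\Gamma$ a compact Lie group. If $[BG_+,Y_\bullet]$ is exact in degrees~$\leq r$ for every finite $p$-group~$G$, then so is $[Y,Y_\bullet]$ for every pointed space~$Y$.
\fresult

\pf Call a spectrum~$Y$ {\em admissible\/} if $[Y,Y_\bullet]$ is exact in degrees~$\leq r$. The $Y_j$ are $p$-complete of finite type, so the groups $[Y,Y_j]$ are naturally compact. Inverse limits of compact groups are exact. Hence admissible spectra are closed under sequential homotopy colimits, as well as under wedges, retracts and mod~$p$ equivalences.

For a compact Lie group~$\Gamma$, the transfer makes $B\Gamma_+$ a retract of $BP_+$, where $P$ is a maximal $p$-toral subgroup. The space $BP$ is mod~$p$ equivalent to a sequential colimit of classifying spaces of finite $p$-groups~\cite{Fe}. So $B\Gamma_+$ is admissible. By the group completion theorem, each component of $\Omega^\infty\bigvee_iB\Gamma_{i+}$ has the mod~$p$ homology of ${\rm colim}_n\prod_iB(\Gamma_i\wr\Sigma_n)$. Each component of $\Omega^\infty ku$ has that of ${\rm colim}_nBU(n)$. Therefore every space $\Omega^\infty Y_j$ is admissible.

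We now construct pointed maps $s_j:\Omega^\infty Y_j\to\Omega^\infty Y_{j+1}$, for $j\leq r$, such that $ds_j+s_{j-1}d=\Id$ in the group $[\Omega^\infty Y_j,Y_j]$. We start with $s_{-2}=0$. Given $s_{j-1}$, the class $\Id-s_{j-1}d$ is a cycle, and it is a boundary because $\Omega^\infty Y_j$ is admissible. This defines~$s_j$. If now $x:Y\to\Omega^\infty Y_j$ satisfies $dx=0$, then $x=d(s_jx)$.
\endpf

\noindent{\bf Proof of Theorem~\ref{whitehead}.}
(a) Let $Z^{(n)}$ be the normalized complex of $Z_\bullet^{\leq n}/Z_\bullet^{\leq n-1}$. Since $\Z_p\St_k$ is projective, the functor
$$Y\longmapsto\big([Y,B\widehat\Gamma_{k+}]\otimes\St_k\big)_{\Sp(W_k)}$$
is represented by a summand $Q'_k$ of~$B\widehat\Gamma_{k+}$. For each chain in~$\mathcal I_k$, the group $\widehat\Gamma_k$ lies in the stabilizer of the corresponding chain of decompositions. These inclusions define a map of complexes from~$Q'_k$, placed in degree~$k$, to~$Z^{(p^k)}$. It induces $\theta$ on $[BG_+,-]$.

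Let $Y_\bullet$ be the cone of this map, or let $Y_\bullet=Z^{(n)}$ if $n$ is not a power of~$p$. Then $[BG_+,Y_\bullet]$ is exact for every~$G$, by Theorem~\ref{layers}. The terms $Y_j$ are retracts of suspension spectra, so $[Y_j,Y_\bullet]$ is exact for all~$j$, by Lemma~\ref{nishida}. Hence $Y_\bullet$ is contractible. For any spectrum~$Y$, the skeletal spectral sequence converging to $[Y,F_n/F_{n-1}]_*$ therefore has its $E^2$-term concentrated in column~$k$ if $n=p^k$, and zero if $n$ is not a power of~$p$. So $F_n/F_{n-1}$ is trivial in the second case. In the first we get a natural isomorphism $[Y,Q_k]\cong[Y,Q'_k]$.

(b) Let $Y$ be a pointed space. We show that $[Y,Q_k]\to[Y,E_k]$ is surjective, which gives the section on taking $Y=\Omega^\infty E_k$. By $(*)$ and Lemmas~\ref{model} and~\ref{nishida}, the map $[\Sigma^tY,F_1]\to[\Sigma^tY,ku]$ is surjective for all $t\geq0$. This settles the case $k=0$.

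Let $k\geq1$. By the same surjectivity, $[Y,E_k]$ is the kernel of
$$[\Sigma^{k-1}Y,F_{p^{k-1}}]\longrightarrow[\Sigma^{k-1}Y,ku]\;.$$
An element~$x$ of this kernel comes from $[Y,Q_k]$ if it maps to zero in $[\Sigma^{k-1}Y,F_{p^k}]$. To see that it does, consider the skeletal spectral sequences
$$E^2_{j,t}(m)=H_j\big([\Sigma^tY,Z^{\leq m}_\bullet]\big)\ \Longrightarrow\ [\Sigma^{j+t}Y,F_m]\;,$$
each of which has finitely many columns. By the proof of~(a), $E^2_{j,t}(p^{k-1})=0$ for $j\geq k$ and all~$t$. So $x$ has skeletal filtration at most $k-1$, and so does its image~$x'$ in $[\Sigma^{k-1}Y,F_{p^k}]$. On the other hand, $(*)$ and Lemma~\ref{nishida} show that, for $t\geq0$,
$$E^2_{j,t}(p^k)=0\quad(0<j<k)\;,\qquad E^2_{0,t}(p^k)\cong[\Sigma^tY,ku]\;.$$
Only terms with $t\geq0$ occur in total degree $k-1$ and filtration at most $k-1$. Therefore $x'$ has filtration zero, and the elements of filtration zero inject into $[\Sigma^{k-1}Y,ku]$. Since $x'$ maps to zero there, $x'=0$.

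In particular, the sequences $0\to\pi_*E_{k+1}\to\pi_*Q_k\to\pi_*E_k\to0$ are exact. Splicing them gives the last assertion.
\endpf

\begin{thebibliography}{BJLSW}
\small
\bibitem[ADL]{ADL} G.~Arone, W.~G.~Dwyer, K.~Lesh, Bredon homology of partition complexes, {\em Doc. Math.} 21 (2016).
\bibitem[AL1]{AL1} G.~Arone, K.~Lesh, Filtered spectra arising from permutative categories, {\em J. Reine Angew. Math.} 604 (2007).
\bibitem[AL2]{AL2} G.~Arone, K.~Lesh, Augmented $\Gamma$-spaces, the stable rank filtration, and a $bu$ analogue of the Whitehead conjecture, {\em Fund. Math.} 207 (2010).
\bibitem[AL3]{AL3} G.~Arone, K.~Lesh, Fixed points of coisotropic subgroups of $\Gamma_k$ on decomposition spaces, {\em Homology Homotopy Appl.} 22 (2020).
\bibitem[At]{At} M.~F.~Atiyah, Characters and cohomology of finite groups, {\em Publ. Math. IH\'ES} 9 (1961).
\bibitem[BJLSW]{BJLSW} J.~Bergner, R.~Joachimi, K.~Lesh, V.~Stojanoska, K.~Wickelgren, Classification of problematic subgroups of $U(n)$, {\em Trans. Amer. Math. Soc.} 371 (2019).
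\bibitem[Bo]{Bo} S.~Bouc, The Dade group of a $p$-group, {\em Invent. Math.} 164 (2006).
\bibitem[BT]{BT} S.~Bouc, J.~Th\'evenaz, A sectional characterization of the Dade group, {\em J. Group Theory} 11 (2008).
\bibitem[BY]{BY} S.~Bouc, E.~Yal\c{c}\i n, Borel--Smith functions and the Dade group, {\em J. Algebra} 311 (2007).
\bibitem[De]{De} P.~Deligne, Les constantes des \'equations fonctionnelles des fonctions $L$, in {\em Modular functions of one variable II}, Lecture Notes in Math. 349, Springer, 1973.
\bibitem[Fe]{Fe} M.~Feshbach, The Segal conjecture for compact Lie groups, {\em Topology} 26 (1987).
\bibitem[HO]{HO} M.~Hausmann, D.~Ostermayr, Filtrations of global equivariant $K$-theory, {\em Math. Z.} 295 (2020).
\bibitem[Ho]{Ho} C.~Hobby, The Frattini subgroup of a $p$-group, {\em Pacific J. Math.} 10 (1960).
\bibitem[Ku]{Ku} N.~J.~Kuhn, A Kahn--Priddy sequence and a conjecture of G.~W.~Whitehead, {\em Math. Proc. Cambridge Philos. Soc.} 92 (1982).
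\bibitem[KP]{KP} N.~J.~Kuhn, S.~B.~Priddy, The transfer and Whitehead's conjecture, {\em Math. Proc. Cambridge Philos. Soc.} 98 (1985).
\bibitem[MSZ]{MSZ} J.~P.~May, V.~P.~Snaith, P.~Zelewski, A further generalization of the Segal conjecture, {\em Quart. J. Math. Oxford} 40 (1989).
\bibitem[Ni]{Ni} G.~Nishida, On the spectra $L(n)$ and a theorem of Kuhn, in {\em Homotopy theory and related topics}, Adv. Stud. Pure Math. 9, 1987.
\bibitem[Se]{Se} G.~Segal, The stable homotopy of complex projective space, {\em Quart. J. Math. Oxford} 24 (1973).
\bibitem[We]{We} P.~J.~Webb, A split exact sequence of Mackey functors, {\em Comment. Math. Helv.} 66 (1991).
\end{thebibliography}

\end{document}
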